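\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\newtheorem{example}[theorem]{\bf Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\sn}{\mathbb S^N}
\newcommand{\CC}{\mathcal C}
\newcommand{\YY}{\mathcal Y}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Minimal immersions of symmetric spaces]{Minimal Immersions and Eigenmaps of Noncompact Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no Hermitian symmetric space of noncompact type admits a minimal isometric immersion into a finite-dimensional sphere. The same holds for $SL(n,\R)/SO(n)$ and for the noncompact real Grassmannians of rank at least two. This extends to higher dimensions the global form of Bryant's theorem on the hyperbolic plane. Closed quotients of these spaces admit no eigenmaps either. In particular, the hyperbolic metric of a closed surface is never extremal for a Laplace eigenvalue in its conformal class. For irreducible closed quotients, we also show that linearly independent nonconstant eigenfunctions are algebraically independent. One step of the argument resembles an idea of Ni and Wang for Klein bottles.
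\end{abstract}

\maketitle

\section{Introduction}

Which Riemannian manifolds occur as minimal submanifolds of spheres is a classical question. A map $\psi:M\to\sn\subset\R^{N+1}$ is an \emph{eigenmap} if
\[
\Delta\psi=-\lambda\psi\qquad\text{for a constant }\lambda>0.
\]
By Takahashi \cite{Ta}, an isometric immersion into a sphere is minimal exactly when it is an eigenmap. He deduced that every irreducible compact symmetric space has such an immersion. These immersions were studied by do Carmo and Wallach \cite{dCW,Wa}, and DeTurck and Ziller \cite{DZ} treated homogeneous spherical space forms. For flat tori see L\"u, Wang and Xie \cite{LWX}.

Much less is known for symmetric spaces of noncompact type. Bryant \cite{Br} proved that no open subset of the hyperbolic plane has a minimal isometric immersion into a sphere. His proof uses the holomorphic differentials of a minimal surface and is two-dimensional. There are also obstructions for K\"ahler manifolds with other targets, due to Calabi \cite{Ca} for holomorphic immersions into projective space and to Di Scala \cite{DS} for minimal immersions into Euclidean space. For spheres, the problem has to our knowledge remained open for every irreducible symmetric space of noncompact type and dimension greater than two.

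A related problem comes from spectral geometry. If a metric on a closed manifold is extremal for a Laplace eigenvalue in its conformal class, then it admits an eigenmap \cite{EI}. Round spheres and flat tori are extremal in this sense; see \cite{Mor} for recent work on tori. Bryant's theorem does not decide whether a hyperbolic surface can be extremal, because an eigenmap need not be conformal.

Another nonexistence result appears in the work of Ni and Wang \cite{NW} on Klein bottles. They expand a conformal map into a sphere in Fourier modes $C_{mn}$ and examine the pointwise constraints at a nonzero frequency. There they meet the cross term $C_{01}\cdot\overline{C_{0,-1}}$. On a torus this term has no sign and may vanish. On a Klein bottle the deck transformation turns it into $|C_{01}|^2$. This gives their improved area bound, and the same mechanism gives their proof that there is no flat minimal Klein bottle.

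We return to noncompact symmetric spaces. Let $\CC$ be the class consisting of
\begin{enumerate}
\item the irreducible Hermitian symmetric spaces of noncompact type, which include the hyperbolic plane and the complex hyperbolic spaces;
\item the spaces $SL(n,\R)/SO(n)$ with $n\ge3$;
\item the spaces $SO_0(m,n)/(SO(m)\times SO(n))$ with $3\le m\le n$.
\end{enumerate}
The case $m=2<n$ belongs to (1). Invariant metrics may be scaled arbitrarily. By a \emph{factor} of a complete locally symmetric space we mean a de Rham factor of its universal cover. All manifolds are connected.

\begin{theorem}\label{thm-min}
A complete locally symmetric space with a factor in $\CC$ admits no minimal isometric immersion into $\sn$, for any $N$.
\end{theorem}

The proof uses holomorphic functions $M_j$ that record the positive frequencies of $\psi$ along horocycles. The constraint $|\psi|^2=1$ forces a cross term between two distant points of a horocycle to tend to zero. Recurrence, like the deck relation on a Klein bottle, turns this cross term into a square. On a closed manifold the recurrence is supplied by the deck group itself, and we can drop the assumption that $\psi$ is isometric.

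\begin{theorem}\label{thm-eig}
Let $M$ be a complete hyperbolic surface, or a closed locally symmetric space all of whose factors are in $\CC$. Then there is no eigenmap from $M$ to $\sn$, for any $N$.
\end{theorem}

\begin{corollary}\label{cor-ext}
Let $M$ be closed and as in Theorem \ref{thm-eig}, and let $k\ge1$. Then its metric is neither a local maximum nor a local minimum of $\lambda_k\operatorname{Vol}^{2/\dim M}$ in its conformal class.
\end{corollary}

We then turn to polynomial relations of arbitrary degree. A closed manifold is called \emph{irreducible} if no finite cover of it is a Riemannian product.

\begin{theorem}\label{thm-alg}
Let $M$ be a closed irreducible locally symmetric space of noncompact type with a factor in $\CC$. Let $\phi_1,\dots,\phi_N$ be linearly independent nonconstant real eigenfunctions, with arbitrary eigenvalues. Then $\phi_1,\dots,\phi_N$ are algebraically independent over $\C$.
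\end{theorem}

Several of our tools come from elsewhere. The integral transform and its polarization are due to Berezin \cite{Ber}; for its real analogues see \cite{Ne}. Polarizing a norm identity goes back to Calabi \cite{Ca}. Analytic continuation of eigenfunctions was used to study their products by Sarnak \cite{Sa}, Bernstein and Reznikov \cite{BR}, and Kr\"otz and Stanton \cite{KS}. The comparison of coefficients in Section \ref{sec-alg} is modelled on a standard argument of differential algebra \cite{Ko}.

We do not settle the problem for all spaces of noncompact type. In particular, real hyperbolic spaces of dimension at least three are not covered; see Remark \ref{rem-open}.

\medskip
\noindent{\bf Plan of the paper.} Section \ref{sec-pre} introduces Berezin maps on the hyperbolic plane and shows that eigenfunctions restrict to such maps. Section \ref{sec-key} studies Berezin maps into spheres. Theorems \ref{thm-min} and \ref{thm-eig} are proved in Section \ref{sec-non}, and Theorem \ref{thm-alg} in Section \ref{sec-alg}. Section \ref{sec-ex} gives examples concerning the hypotheses. Four auxiliary lemmas are proved in the Appendix.

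\section{Berezin maps and symmetric spaces}\label{sec-pre}

\subsection{Berezin maps on the hyperbolic plane}

Let $\HH$ and $\HH^-$ be the upper and lower half-planes. For $z\in\HH$ we write $\eta=\im z$. Fix an integer $\nu\ge2$. For $x,z\in\HH$ and $w\in\HH^-$, set
\[
k(x,w;z)=\frac{(x-w)(z-\bar z)}{(x-\bar z)(z-w)},\qquad
\dd\sigma=\frac{\nu-1}{4\pi}\,\frac{\dd A}{\eta^2},
\]
where $\dd A$ is Lebesgue measure. Both are invariant under $SL(2,\R)$. In the unit disc model,
\[
k(x,\bar x;z)=\frac{(1-|x|^2)(1-|z|^2)}{|1-\bar xz|^2},
\]
and the identity $\int k(x,\bar x;z)^\nu\,\dd\sigma(z)=1$ reads
\begin{equation}\label{eq-rep}
\frac{\nu-1}{\pi}\int_{|z|<1}\frac{(1-|z|^2)^{\nu-2}}{|1-\bar xz|^{2\nu}}\,\dd A=(1-|x|^2)^{-\nu}.
\end{equation}

\begin{definition}
A vector-valued map $\psi$ on $\HH$ is a \emph{Berezin map} of order $\nu$ if
\[
\psi(x)=\int_\HH k(x,\bar x;z)^\nu\,v(z)\,\dd\sigma(z)
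\]
for a bounded measurable map $v$, called its \emph{symbol}. Its \emph{polarization} is
\[
Z(x,w)=\int_\HH k(x,w;z)^\nu\,v(z)\,\dd\sigma(z).
\]
\end{definition}

The map $Z$ is holomorphic on $\HH\times\HH^-$, and $Z(x,\bar x)=\psi(x)$. For $s\in SL(2,\R)$, the map $\psi\circ s$ has symbol $v\circ s$ and polarization $Z(sx,sw)$. Throughout, the dot product on complex vectors is the bilinear one.

\begin{lemma}\label{lem-basic}
\begin{enumerate}
\item A measure $\mu$ on $\HH$ with $\int k(\ii,-\ii;z)^\nu\dd|\mu|<\infty$ is determined by the function $x\mapsto\int k(x,\bar x;z)^\nu\dd\mu$. In particular, the symbol is unique.
\item Berezin maps with uniformly bounded symbols converge pointwise if and only if their symbols converge weakly$^*$. In that case they converge in $C^\infty_{\rm loc}$ to a Berezin map.
\item If $P(\psi)\equiv0$ for a polynomial $P$, then $P(Z)\equiv0$.
\end{enumerate}
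\end{lemma}

\begin{proof}
For (1), pass to the disc and divide by $(1-|x|^2)^\nu$. The Taylor coefficients at $x=0$ are nonzero multiples of the moments of the finite measure $(1-|z|^2)^\nu\mu$.

For (2), weak$^*$ convergence of the symbols gives pointwise convergence of the polarizations. These are locally uniformly bounded, so Montel's theorem applies. The converse follows from (1) and weak$^*$ compactness.

For (3), a holomorphic function on $\HH\times\HH^-$ that vanishes on the totally real set $\{w=\bar x\}$ is zero.
\end{proof}

\subsection{Restriction of eigenfunctions}

Let $X\in\CC$, and let $G$ be the identity component of its isometry group. The following lemma is the only place where we use the definition of $\CC$. It is proved in Appendix \ref{app-kernel}.

\begin{lemma}\label{lem-kernel}
There are a homomorphism $SL(2,\R)\to G$, an equivariant embedding $\iota:\HH\to X$, and a continuous $G$-invariant function $\Theta:X\times X\to[1,\infty)$ with the following properties.
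\begin{enumerate}
\item $\Theta(p,q)=1$ if and only if $p=q$, and $\Theta(p,q)\ge c\,e^{\delta\operatorname{dist}(p,q)}$ for some $c,\delta>0$.
\item For each integer $\nu\ge2$ there are compactly supported positive measures $\mu_q$ on $\HH$, weakly continuous in $q\in X$, such that
\[
\Theta(\iota(x),q)^{-\nu}=\int_\HH k(x,\bar x;z)^\nu\,\dd\mu_q(z).
\]
\end{enumerate}
\end{lemma}

By equivariance, $\iota$ is a homothety. Let $X'$ be any simply connected symmetric space, possibly a point. For a function $f$ on $X\times X'$ and $\omega=(g,p')\in G\times X'$, put
\[
f_\omega(x)=f(g\,\iota(x),p').
\]
The group $SL(2,\R)$ acts on the right on the first component of $\omega$, and $f_{\omega s}=f_\omega\circ s$.

\begin{proposition}\label{prop-res}
Let $f$ be a bounded eigenfunction of the Laplacian on $X\times X'$. For every sufficiently large $\nu$, all the $f_\omega$ are Berezin maps of order $\nu$, and their symbols are uniformly bounded.
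\end{proposition}

\begin{proof}
Let $E$ be the Banach space of bounded eigenfunctions with the same eigenvalue as $f$. Interior estimates and homogeneity give $\|\nabla u\|_\infty\le C\|u\|_\infty$ for $u\in E$. For large $\nu$, define
\[
(B_\nu u)(p,p')=c_\nu\int_X\Theta(p,q)^{-\nu}u(q,p')\,\dd q,
\]
with $c_\nu$ chosen so that $B_\nu1=1$. On $G\times X'$ this is an average of right translates. These commute with the Casimir operator of $G$ and with the Laplacian of $X'$, so $B_\nu$ preserves $E$. By Lemma \ref{lem-kernel}(1),
\[
\|B_\nu u-u\|_\infty\le C\|u\|_\infty\;c_\nu\!\int_X\operatorname{dist}(p,q)\,\Theta(p,q)^{-\nu}\,\dd q=o(1)\|u\|_\infty
\]
as $\nu\to\infty$. Hence $B_\nu$ is invertible on $E$ for large $\nu$, and $f=B_\nu u$ with $u\in E$.

Lemma \ref{lem-kernel}(2) now gives
\[
f_\omega(x)=\int k(x,\bar x;z)^\nu\,\dd\mu^u,\qquad \mu^u=c_\nu\int_Xu(gq,p')\,\mu_q\,\dd q.
\]
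The same formula with $u=1$ gives $\int k(x,\bar x;z)^\nu\dd\mu^1=1$ for all $x$. So $\mu^1=\sigma$ by Lemma \ref{lem-basic}(1). Therefore $|\mu^u|\le\|u\|_\infty\sigma$, and the density of $\mu^u$ is the required symbol.
\end{proof}

\section{On Berezin maps into spheres}\label{sec-key}

We call a map $\psi$ on $\HH$ \emph{recurrent} if $\psi(\cdot+t_n)\to\psi$ pointwise for some real sequence $t_n\to+\infty$. This holds, for instance, if $\psi$ is invariant under a deck transformation $x\mapsto x+1$.

\begin{theorem}\label{thm-key}
A recurrent Berezin map $\psi:\HH\to\sn$ depends only on $\im x$.
\end{theorem}

We prepare the proof with two lemmas and a proposition. The symbol $v$ of $\psi$ is real by uniqueness. For $j\ge0$, set
\[
M_j(x)=\int_\HH\frac{(z-\bar z)^{\nu+j}}{(x-\bar z)^{\nu+j+1}}\,v(z)\,\dd\sigma(z).
\]
Since $\eta\le|x-\bar z|$, the integrand is at most $C|x-\bar z|^{-3}\dd A$ in modulus. So $M_j$ is holomorphic on $\HH$ and
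\begin{equation}\label{eq-Mbound}
|M_j(x)|\le C_j\|v\|_\infty/\im x.
\end{equation}
The translate $\psi(\cdot+t)$ gives the functions $M_j(\cdot+t)$. Moreover, each derivative $M_j^{(n)}(x)$ is weak$^*$ continuous in $v$.

The first lemma says that the $M_j$ detect every nonzero horizontal frequency.

\begin{lemma}\label{lem-fourier}
If $v$ is real and $M_j\equiv0$ for all $j\ge0$, then $v$ depends only on $\eta$.
\end{lemma}

The second lemma describes the part of $Z$ that comes from a large half-disc. For $R\ge3$, put
\[
Z^R(x,w)=\int_{\HH\cap\{|z|<R\}}k(x,w;z)^\nu\,v\,\dd\sigma.
\]
It is holomorphic for $x\in\HH$ and $|w|>R$.

\begin{lemma}\label{lem-exp}
Let $|w|\ge3R$.
\begin{enumerate}
\item $Z^R(x,w)=O(\log R)$ for $|x-\ii|\le\frac12$.
\item If $M_l\equiv0$ for all $l<j$, and $a\ge j+2$, then
\[
\partial_x^aZ^R(\ii,w)=\kappa_{a,j}\,\frac{M_j^{(a-j-1)}(\ii)}{(\ii-w)^{j}}+O(R^{-j-1}),
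\]
where $\kappa_{a,j}$ is a nonzero real constant.
\end{enumerate}
The implied constants depend only on $\nu$, $a$, $j$ and a bound for $\|v\|_\infty$.
\end{lemma}

Both lemmas are proved in Appendix \ref{app-key}. We next extract the cross term from the constraint.

\begin{proposition}\label{prop-cross}
Let $\psi:\HH\to\sn$ be a Berezin map, and let $j\ge0$. If $M_l\equiv0$ for all $l<j$, then
\begin{equation}\label{eq-cross}
\lim_{t\to+\infty}M_j^{(2j+1)}(\ii)\cdot\overline{M_j^{(2j+1)}(t+\ii)}=0.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem-basic}(3), $Z\cdot Z\equiv1$. Set $m=3j+2$. We compute the identity
\begin{equation}\label{eq-der}
\partial_x^m\partial_w^m(Z\cdot Z)=0\qquad\text{at }(x,w)=(\ii,t-\ii)
\end{equation}
for large $t$, up to an error $o(t^{-2j})$.

Write $Z=Z_1+Z_2+Z_0$. Here $Z_1$ is the integral over $\{|z|<t/4\}$, $Z_2$ is the integral over $\{|z-t|<t/4\}$, and $Z_0$ is the integral over the rest of $\HH$. Consider the discs
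\begin{gather*}
U=\{|x-\ii|\le\tfrac12\},\qquad U_t=\{|x|\le t/8\},\\
V=\{|w-t+\ii|\le\tfrac12\},\qquad V_t=\{|w-t|\le t/8\}.
\end{gather*}
Lemma \ref{lem-exp} with $R=t/4$ applies to $Z_1$ on $U\times V_t$. Since $v$ is real and $k(x,w;z)=\overline{k(\bar w,\bar x;z)}$, the same lemma for the symbol $v(\cdot+t)$ applies to $Z_2$ on $U_t\times V$. Thus $Z_1$ and $Z_2$ are holomorphic and $O(\log t)$ on these sets. For $a\ge j+2$ we also have
\begin{equation}\label{eq-two}
\begin{aligned}
\partial_x^aZ_1(\ii,w)&=\kappa_{a,j}\,\frac{M_j^{(a-j-1)}(\ii)}{(\ii-w)^{j}}+O(t^{-j-1}),&&w\in V_t,\\
\partial_w^aZ_2(x,t-\ii)&=\kappa_{a,j}\,\frac{\overline{M_j^{(a-j-1)}(t+\ii)}}{(t-\ii-x)^{j}}+O(t^{-j-1}),&&x\in U_t.
\end{aligned}
\end{equation}
By \eqref{eq-Mbound} and Cauchy's estimate, the numerators are bounded independently of $t$.

Let $(x,w)\in U_t\times V_t$, and let $z$ be in the region defining $Z_0$. Then $|x-\bar z|\ge|z|/2$ and $|z-w|\ge|z-t|/2\ge|z|/10$. Hence $|k|^\nu\dd\sigma\le Ct^\nu|z|^{-\nu-2}\dd A$. So $Z_0$ is holomorphic and $O(1)$ on $U_t\times V_t$.

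It follows that $(Z_1+Z_0)\cdot(Z_1+Z_0)$ is $O(\log^2t)$ on $U\times V_t$, and that $Z_2\cdot(Z_2+2Z_0)$ is $O(\log^2t)$ on $U_t\times V$. By Cauchy's estimate, their contributions to \eqref{eq-der} are $O(t^{-m}\log^2t)=o(t^{-2j})$.

There remains $2Z_1\cdot Z_2$. Leibniz's rule gives terms
\[
T_{ab}=\partial_x^a\partial_w^bZ_1\cdot\partial_x^{m-a}\partial_w^{m-b}Z_2,\qquad0\le a,b\le m.
\]
Put $e=b+(m-a)$. We distinguish three cases.
\begin{enumerate}
\item If $e>2j$, Cauchy's estimate gives $T_{ab}=O(t^{-e}\log^2t)=o(t^{-2j})$.
\item If $1\le e\le2j$, then $a\ge j+2$ and $m-b\ge j+2$. So \eqref{eq-two} and Cauchy's estimate on $V_t$ and $U_t$ give $T_{ab}=O(t^{-2j-e})$.
\item If $e=0$, then $(a,b)=(m,0)$, and \eqref{eq-two} gives
\[
T_{m0}=\frac{(-1)^j\kappa_{m,j}^2}{(t-2\ii)^{2j}}\,M_j^{(2j+1)}(\ii)\cdot\overline{M_j^{(2j+1)}(t+\ii)}+O(t^{-2j-1}).
\]
\end{enumerate}
Multiplying \eqref{eq-der} by $t^{2j}$ yields \eqref{eq-cross}.
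\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-key}]
We show by induction on $j$ that $M_j\equiv0$. Suppose that $M_l\equiv0$ for $l<j$. By recurrence and Lemma \ref{lem-basic}(2), $v(\cdot+t_n)\to v$ weakly$^*$. Hence $M_j^{(2j+1)}(t_n+\ii)\to M_j^{(2j+1)}(\ii)$, and \eqref{eq-cross} becomes
\[
\big|M_j^{(2j+1)}(\ii)\big|^2=0.
\]
Every horizontal translate of $\psi$ satisfies the same hypotheses. So $M_j^{(2j+1)}$ vanishes on the line $\im x=1$, and $M_j$ is a polynomial. By \eqref{eq-Mbound} it is zero.

By Lemma \ref{lem-fourier}, $v$ is invariant under horizontal translations. The same is then true of $\psi$.
\end{proof}

\begin{corollary}\label{cor-limit}
For every Berezin map $\psi:\HH\to\sn$, some $C^\infty_{\rm loc}$ limit of horizontal translates of $\psi$ depends only on $\im x$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem-basic}(2), the closure of $\{\psi(\cdot+t):t\in\R\}$ in $C^\infty_{\rm loc}$ is a compact metrizable set of Berezin maps into $\sn$. Translation is a continuous flow on this set. By Birkhoff's recurrence theorem the flow has a recurrent point, to which Theorem \ref{thm-key} applies.
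\end{proof}

\section{Nonexistence of minimal immersions and eigenmaps}\label{sec-non}

\begin{proof}[Proof of Theorem \ref{thm-min}]
Suppose that such an immersion exists, and lift it to the universal cover $X\times X'$, with $X\in\CC$. By Takahashi's theorem, the components of the lift $\psi$ are bounded eigenfunctions. Fix $\omega\in G\times X'$. By Proposition \ref{prop-res}, $\psi_\omega:\HH\to\sn$ is a Berezin map. It is also a homothetic immersion, so its horizontal derivative at $x$ has length $c/\im x$ for a constant $c>0$. This property passes to all $C^\infty_{\rm loc}$ limits of horizontal translates, which contradicts Corollary \ref{cor-limit}.
\end{proof}

Now let $M$ be closed, with universal cover $X\times X'$ and $X\in\CC$. After passing to a finite cover, we may assume that the deck group $\Gamma$ lies in $G\times\operatorname{Isom}(X')$. Then
\begin{equation}\label{eq-Y}
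\YY=\Gamma\backslash(G\times X')
\end{equation}
is a compact manifold. The right action of $G$ on $\YY$ preserves a smooth positive probability measure. For a function $f$ on $M$, the function $f_\omega$ depends only on the class of $\omega$ in $\YY$. Let $n_t\in SL(2,\R)$ be the translation $x\mapsto x+t$.

\begin{proof}[Proof of Theorem \ref{thm-eig}]
Suppose that $\psi$ is an eigenmap with eigenvalue $\lambda>0$.

First let $M$ be a complete hyperbolic surface, and lift $\psi$ to $\HH$. By Proposition \ref{prop-res} and Corollary \ref{cor-limit}, there is an eigenmap that depends only on $\eta$. Its components are bounded solutions of $\eta^2f''=-\lambda f$ on $(0,\infty)$. The exponents of this Euler equation are the roots of $s(1-s)=\lambda$, and both have positive real part. So every nonzero solution is unbounded, a contradiction.

Next let $M$ be closed, and let $X$ be one of its factors. By Poincar\'e's recurrence theorem, for almost every $\omega\in\YY$ there are $t_l\to+\infty$ with $\omega n_{t_l}\to\omega$. For such $\omega$ the Berezin map $\psi_\omega$ is recurrent. By Theorem \ref{thm-key}, its horizontal derivative vanishes. By continuity this holds for all $\omega\in\YY$.

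Thus $\dd\psi$ annihilates all $G$-translates of a nonzero tangent vector of $X$. The isotropy representation of $X$ is irreducible, so these translates span every tangent space of $X$. Hence $\psi$ is constant along $X$. Applying this to each factor shows that $\psi$ is constant, which contradicts $\lambda>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-ext}]
El Soufi and Ilias \cite{EI} proved the following. If a metric is critical for $\lambda_k$ among the conformal metrics of the same volume, in particular if it is a local extremum, then there are finitely many $\lambda_k$-eigenfunctions whose squares sum to $1$. These form an eigenmap, which Theorem \ref{thm-eig} excludes.
\end{proof}

\section{Algebraic independence of eigenfunctions}\label{sec-alg}

In this section $M$ is as in Theorem \ref{thm-alg}, and $\YY$ is given by \eqref{eq-Y}. Let $B\subset SL(2,\R)$ be the group of maps $b(x)=ax+t$ with $a>0$. We use Moore's theorem \cite{Mo}: for an irreducible lattice in a connected semisimple Lie group with finite center and no compact factors, every closed noncompact subgroup acts ergodically on the quotient. Writing $X'=G'/K'$, we see that $\YY$ is an equivariant quotient of $\Gamma\backslash(G\times G')$, after a further finite cover if necessary. So $B$ acts ergodically on $\YY$.

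For a function $c$ on $\YY$, define $c_\omega$ on $\HH$ by $c_\omega(b(\ii))=c(\omega b)$ for $b\in B$. This agrees with our notation for functions on $M$. The next lemma is proved in Appendix \ref{app-alg}.

\begin{lemma}\label{lem-liou}
Let $c$ be a measurable complex function on a $B$-invariant subset of $\YY$ of full measure. Suppose that each $c_\omega$ is holomorphic and that $\im x\,|c_\omega'(x)|$ is uniformly bounded. Then $c_\omega$ is constant for almost every $\omega$.
\end{lemma}

Let $\psi=(\phi_1,\dots,\phi_N)$. By Proposition \ref{prop-res}, the maps $\psi_\omega$ are Berezin maps of a common order $\nu$ with uniformly bounded symbols. Let $Z_\omega$ be their polarizations. Let $F_\omega=-\nu M_0$, computed from the symbol of $\psi_\omega$. By Lemma \ref{lem-basic}(2), $F_\omega(x)$ is continuous in $(\omega,x)$. A change of variables gives
\begin{equation}\label{eq-cov}
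F_{\omega b}(x)=b'(x)\,F_\omega(b(x)),\qquad b\in B.
\end{equation}

\begin{lemma}\label{lem-F}
\begin{enumerate}
\item As $\tau\to+\infty$, we have $\partial_xZ_\omega(x,-\ii\tau)\to F_\omega(x)$, uniformly in $\omega$ and locally uniformly in $x$.
\item The vectors $F_\omega(x)$, for $\omega\in\YY$ and $x\in\HH$, span $\C^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Direct differentiation gives
\[
\partial_x(k^\nu)=-\nu\,\frac{(z-\bar z)^\nu}{(x-\bar z)^{\nu+1}}\cdot\frac{\bar z-w}{z-w}\Big(\frac{x-w}{z-w}\Big)^{\nu-1}.
\]
For $w=-\ii\tau$, the product of the last two factors is bounded by $(1+|x|/\tau)^{\nu-1}$ and tends to $1$. Dominated convergence proves (1).

For (2), suppose that $\ell\cdot F_\omega\equiv0$ for all $\omega$, where $\ell\in\C^N$. For $s\in SO(2)$ we have
\[
\big|\ell\cdot\partial_xZ_\omega(\ii,s(-\ii\tau))\big|=\big|\ell\cdot\partial_xZ_{\omega s}(\ii,-\ii\tau)\big|.
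\]
By (1), the holomorphic function $w\mapsto\ell\cdot\partial_xZ_\omega(\ii,w)$ therefore tends to zero uniformly on large hyperbolic circles about $-\ii$. By the maximum principle it vanishes.

Put $\phi=\ell\cdot\psi$. Taking $w=-\ii$ shows that $\partial\phi_\omega/\partial x$ vanishes at $\ii$ for every $\omega$, and hence everywhere. Lemma \ref{lem-liou} applied to $\bar\phi$ shows that $\phi$ is $B$-invariant, so it is constant by ergodicity. The $\phi_i$ are linearly independent and have mean zero. Thus $\ell=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-alg}]
Suppose that $P(\psi)\equiv0$ for a nonzero polynomial $P$. Set $W_\omega(x)=\int_\ii^xF_\omega(z)\,\dd z$.

{\bf Step 1.} For each $\omega$, some nonzero polynomial vanishes on $W_\omega(\HH)$. Indeed, $P(Z_\omega)\equiv0$ by Lemma \ref{lem-basic}(3). So the polynomial $P(Z_\omega(\ii,-\ii\tau)+\cdot)$ vanishes at the points
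\[
Z_\omega(x,-\ii\tau)-Z_\omega(\ii,-\ii\tau).
\]
These converge to $W_\omega(x)$ by Lemma \ref{lem-F}(1). Normalize the polynomials to have norm one, and take a subsequential limit as $\tau\to\infty$.

{\bf Step 2.} Let $d(\omega)$ be the least degree of a nonzero polynomial vanishing on $W_\omega(\HH)$. It is at least $1$. Let $I_\omega$ be the space of polynomials of degree at most $d(\omega)$ that vanish there. Let $T_\omega$ be the space of their homogeneous parts of degree $d(\omega)$. These objects are measurable in $\omega$, because they are determined by countably many linear equations with continuous coefficients.

By \eqref{eq-cov}, $W_{\omega b}(x)=W_\omega(b(x))-W_\omega(b(\ii))$. Hence
\[
I_{\omega b}=\{Q(\cdot+W_\omega(b(\ii))):Q\in I_\omega\}.
\]
So $d(\omega)$ and $T_\omega$ are $B$-invariant. By ergodicity, they take constant values $d$ and $T$ on a $B$-invariant set of full measure.

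{\bf Step 3.} Fix $0\ne H\in T$. By the minimality of $d$, there is a unique $Q_\omega\in I_\omega$ with leading part $H$. Let $c(\omega)$ be its homogeneous part of degree $d-1$. By uniqueness, $Q_{\omega b}=Q_\omega(\cdot+W_\omega(b(\ii)))$. Comparing the parts of degree $d-1$ gives
\[
c_\omega(x)=c(\omega)+\partial_{W_\omega(x)}H,
\]
where $\partial_u$ is the derivative in the direction $u\in\C^N$. Thus $c_\omega$ is holomorphic, with $c_\omega'(x)=\partial_{F_\omega(x)}H$. By \eqref{eq-Mbound}, Lemma \ref{lem-liou} applies to each coefficient of $c$. Therefore $\partial_{F_\omega(x)}H=0$ for almost every $\omega$, and for every $\omega$ by continuity. By Lemma \ref{lem-F}(2), $H$ is constant. This contradicts $d\ge1$.
\end{proof}

\begin{corollary}
Let $M$ be as in Theorem \ref{thm-alg}.
\begin{enumerate}
\item The product of two nonconstant real eigenfunctions is never a finite sum of eigenfunctions.
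\item If $\phi_1,\dots,\phi_N$ is a real basis of a nonconstant eigenspace, then $1$ and the products $\phi_i\phi_j$ with $i\le j$ are linearly independent.
\end{enumerate}
\end{corollary}

\begin{proof}
A failure of either statement is a nontrivial polynomial relation of degree at most two among linearly independent nonconstant eigenfunctions.
\end{proof}

Part (2) implies that every eigenvalue satisfies the strong Arnold hypothesis of Colin de Verdi\`ere \cite{CdV} for perturbations by potentials.

\section{Examples}\label{sec-ex}

\begin{example}
The target must be finite-dimensional. Let $X=G/K\in\CC$, and let $\pi$ be a nontrivial irreducible unitary representation of $G$ with a $K$-fixed unit vector $u$. Then $gK\mapsto\pi(g)u$ is a homothetic minimal immersion into the unit sphere of a Hilbert space. Here \eqref{eq-cross} reflects the decay of matrix coefficients, and the horizontal translates have no recurrent limit.
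\end{example}

\begin{example}
In higher rank, Theorem \ref{thm-eig} needs $M$ to be closed. For real $\xi\ne0$, the map
\[
\HH\times\HH\to\mathbb S^1,\qquad(z_1,z_2)\mapsto(\im z_1/\im z_2)^{\ii\xi},
\]
is an eigenmap with $\lambda=2\xi^2$. Its restriction to the first factor is a recurrent Berezin map that is not constant. So the conclusion of Theorem \ref{thm-key} cannot be improved to constancy.
\end{example}

\begin{example}
Theorem \ref{thm-alg} needs irreducibility. On a product of two closed hyperbolic surfaces, take nonconstant eigenfunctions $\phi_1$ of the first factor and $\phi_2$ of the second. Then $\phi_3=\phi_1\phi_2$ is a third, linearly independent, eigenfunction.
\end{example}

\begin{remark}\label{rem-open}
The irreducible spaces of noncompact type outside $\CC$ are the real hyperbolic spaces of dimension at least three, the spaces attached to $Sp(m,n)$, to $SU^*(2n)$ and to the complex groups, and the non-Hermitian exceptional spaces, apart from low-dimensional coincidences with members of $\CC$. We have no substitute for Lemma \ref{lem-kernel} for these spaces, and we leave them open. Also, Bryant's theorem is local, whereas Theorem \ref{thm-min} uses completeness.
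\end{remark}

\appendix
\section{Auxiliary lemmas}

\subsection{Proof of Lemma \ref{lem-kernel}}\label{app-kernel}

We use the disc model of $\HH$. In each case we show that
\begin{equation}\label{eq-form}
\Theta(\iota(x),q)=C\,\frac{|1-\bar xa|^2-r^2|x|^2}{1-|x|^2},\qquad C>0,\quad r\ge0,\quad|a|+r<1,
\end{equation}
possibly after an automorphism of the disc. All of these data will depend continuously on $q$.

This implies property (2). Indeed, \eqref{eq-rep} with $\bar x$ replaced by $r\bar x/(1-\bar xa)$ gives
\[
\big(|1-\bar xa|^2-r^2|x|^2\big)^{-\nu}=\frac{\nu-1}\pi\int_{|\zeta|<1}\frac{(1-|\zeta|^2)^{\nu-2}}{|1-\bar x(a+r\zeta)|^{2\nu}}\,\dd A(\zeta).
\]
So $\Theta(\iota(x),q)^{-\nu}$ is a positive superposition of the kernels $k(x,\bar x;z)^\nu$ with $|z-a|\le r$.

For property (1), we find in each case that $\Theta$ equals $\prod_j\cosh t_j$ or its square, where the $t_j$ are linear coordinates of $q$ in a maximal flat centred at $p$.

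{\bf Case 1.} Let $X$ be Hermitian, realized as a circled bounded symmetric domain. We use the following standard facts \cite{FK,Lo}. The Bergman kernel is a constant multiple of a negative power of the generic norm $h(p,q)$. This is a polynomial in $(p,\bar q)$ with no zeros on $X\times X$. If $q$ is conjugate under the isotropy group at $0$ to $\sum_j(\tanh t_j)e_j$ for a frame of primitive tripotents $e_j$, then $h(q,q)=\prod_j\cosh^{-2}t_j$. For a primitive tripotent $e$, the disc $\iota(x)=xe$ is an equivariant orbit of $SU(1,1)$, and
\[
h(q,xe)=1-\bar x\,a(q),
\]
where $a$ is linear, $a(e)=1$, and $|a|<1$ on $X$. Set
\[
\Theta(p,q)=\frac{|h(q,p)|^2}{h(p,p)\,h(q,q)}.
\]
It is $G$-invariant by the transformation law of the Bergman kernel, and $\Theta(0,q)=\prod_j\cosh^2t_j$. Formula \eqref{eq-form} holds with $r=0$ and $C=h(q,q)^{-1}$.

{\bf Case 2.} Let $X$ be the space of positive definite $n\times n$ matrices of determinant one. Set
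\[
\Theta(p,q)=\det\frac{p+q}2.
\]
If $p=I$ and $q$ has eigenvalues $e^{2t_j}$, then $\Theta=\prod_j\cosh t_j$. Identify the hyperbolic plane with the matrices $p_0$ of the same kind for $n=2$, and let $\iota(p_0)=\operatorname{diag}(p_0,I_{n-2})$. Writing $q$ in the corresponding blocks, we get
\[
\det(\iota(p_0)+q)=\det(I+q_{22})\det(p_0+q'),\qquad q'=q_{11}-q_{12}(I+q_{22})^{-1}q_{21}.
\]
The matrix $q'$ is positive definite. Write $q'=\beta q_0$ with $\beta>0$ and $\det q_0=1$. In a disc coordinate $x$ centred at $q_0$,
\[
\det(p_0+q')=1+\beta^2+2\beta\cosh\operatorname{dist}(p_0,q_0)=\frac{(1+\beta)^2-(1-\beta)^2|x|^2}{1-|x|^2}.
\]
This is \eqref{eq-form} with $a=0$ and $r=|1-\beta|/(1+\beta)$.

{\bf Case 3.} Let $X$ be the set of real $m\times n$ matrices of operator norm less than one. Set
\[
\Theta(p,q)=\frac{\det(I-pq^T)}{\sqrt{\det(I-pp^T)\det(I-qq^T)}}.
\]
Its square is the restriction of the function of Case 1 for $SU(m,n)$, so it is $G$-invariant. If $q$ has singular values $\tanh t_j$, then $\Theta(0,q)=\prod_j\cosh t_j$.

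Let $\iota(x)$ have multiplication by $x$ on $\R^2=\C$ as its upper left $2\times2$ block, and zeros elsewhere. This is an equivariant orbit of $SU(1,1)\subset SO_0(2,2)$. The upper left block of $q$ is a map $\zeta\mapsto a\zeta+b\bar\zeta$ with $|a|+|b|<1$, and its transpose is $\zeta\mapsto\bar a\zeta+b\bar\zeta$. Hence
\[
\det(I-\iota(x)q^T)=|1-x\bar a|^2-|b|^2|x|^2,\qquad\det(I-\iota(x)\iota(x)^T)=(1-|x|^2)^2.
\]
This is \eqref{eq-form} with $r=|b|$. \qed

\subsection{Auxiliary lemmas in Section \ref{sec-key}}\label{app-key}

\begin{proof}[Proof of Lemma \ref{lem-fourier}]
For $f\in C_c^\infty(0,\infty)$, put $\check f(z)=\int f(\xi)e^{-\ii\xi\bar z}\dd\xi$. Two integrations by parts give
\[
|\check f(t+\ii\eta)|\le C(1+t^2)^{-1}e^{-\delta\eta}
\]
for some $\delta>0$. For $n=\nu+j+1$ we have
\[
(x-\bar z)^{-n}=\frac{(-\ii)^n}{(n-1)!}\int_0^\infty\xi^{n-1}e^{\ii\xi(x-\bar z)}\,\dd\xi.
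\]
Choose a Schwartz function $\chi$ with $\int\chi(t)e^{\ii\xi t}\dd t=f(\xi)\xi^{1-n}e^{\xi}$. Then $\int\chi(t)M_j(t+\ii)\,\dd t$ is a nonzero multiple of
\[
\int_0^\infty\eta^j\,u(\eta)\,\dd\eta,\qquad u(\eta)=\eta^{\nu-2}\int_\R\check f(t+\ii\eta)\,v(t+\ii\eta)\,\dd t.
\]
So all moments of $u$ vanish. Since $u$ decays exponentially, its Laplace transform is holomorphic near $0$ and vanishes there to infinite order. Hence $u=0$ almost everywhere.

Let $f$ run through a countable dense set. It follows that, for almost every $\eta$, the Fourier transform of $v(\cdot+\ii\eta)$ vanishes on $(0,\infty)$. Since $v$ is real, it also vanishes on $(-\infty,0)$. A bounded function whose Fourier transform is supported at the origin is constant.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-exp}]
Put $\alpha=z-\bar z$, $\beta=x-\bar z$ and $s=x-w$. Then $|\alpha|\le2|\beta|$, and
\[
k^\nu=\frac{\alpha^\nu s^\nu}{\beta^\nu(z-w)^\nu},\qquad\frac{z-w}s=1+\frac{\alpha-\beta}s.
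\]
For $|x-\ii|\le\frac12$, $|z|<R$ and $|w|\ge3R$, the quotient $|s|/|z-w|$ is bounded and $|\beta|\ge|z+\ii|/2$. Thus $|k|^\nu\dd\sigma\le C|z+\ii|^{-2}\dd A$, which proves (1).

For (2), note that $\alpha$ and $z-w$ do not depend on $x$. Leibniz's rule for $s^\nu\beta^{-\nu}$ gives
\[
\partial_x^a(k^\nu)=\frac{\alpha^\nu}{\beta^{\nu+a}}\;\Pi_a\Big(\frac\beta s\Big)\Big(1+\frac{\alpha-\beta}s\Big)^{-\nu},
\]
where $\Pi_a$ is a real polynomial with $\Pi_a(0)=(-1)^a\nu(\nu+1)\cdots(\nu+a-1)\ne0$.

Take $x=\ii$. Then $\alpha/s$ and $\beta/s$ are bounded, and $|\alpha-\beta|/|s|\le(R+1)/(3R-1)\le\frac12$. Expand the product of the last two factors to order $j$ in $(\alpha/s,\beta/s)$. The remainder is $O(|\beta/s|^{j+1})$. Since $a\ge j+2$, it contributes at most
\[
CR^{-j-1}\int_\HH|\beta|^{j-a-1}\,\dd A=O(R^{-j-1}).
\]
The monomial $(\alpha/s)^l(\beta/s)^n$, with $l+n\le j$, contributes a constant multiple of
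\[
s^{-l-n}\int_{\HH\cap\{|z|<R\}}\frac{\alpha^{\nu+l}}{\beta^{\nu+a-n}}\,v\,\dd\sigma.
\]
The integrand is $O(|\beta|^{l+n-a-2})\dd A$. So extending the integral to all of $\HH$ changes this term by $O(R^{-a})$. The integral over $\HH$ is a nonzero real multiple of $M_l^{(a-l-n-1)}(\ii)$, which vanishes for $l<j$. The only remaining monomial has $(l,n)=(j,0)$. Its coefficient is $\Pi_a(0)\binom{-\nu}{j}\ne0$, and (2) follows.
\end{proof}

\subsection{Proof of Lemma \ref{lem-liou}}\label{app-alg}

We begin with a general fact. Let $D$ be differentiation along a flow that preserves a probability measure. Suppose that a real measurable function $u$ is $C^1$ along the orbits and that $Du$ is bounded. Then $\int Du=0$. For bounded $u$ this follows by applying dominated convergence to the difference quotients. In general, apply the bounded case to $R\arctan(u/R)$ and let $R\to\infty$.

Let $D_1$ and $D_2$ be differentiation along the flows on $\YY$ given by $x\mapsto x+t$ and $x\mapsto e^tx$. In the coordinate $x=t+\ii\eta$ on a $B$-orbit, $D_1=\eta\partial_t$ and $D_2=\eta\partial_\eta$. For $u=\log(1+|c|^2)$ we therefore get
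\[
(D_1^2+D_2^2-D_2)u=\eta^2(u_{tt}+u_{\eta\eta})=\frac{4\eta^2|c_\omega'|^2}{(1+|c_\omega|^2)^2}.
\]
By assumption $\eta|c_\omega'|$ is bounded, and by Cauchy's estimate so is $\eta^2|c_\omega''|$. Hence $D_iu$ and $D_i^2u$ are bounded for $i=1,2$. The left side thus has integral zero over $\YY$. So $c_\omega'(\ii)=0$ for almost every $\omega$. By $B$-invariance of the measure and Fubini's theorem, $c_\omega'\equiv0$ for almost every $\omega$. \qed

\end{document}
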